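\documentclass[12pt,a4paper]{article}
\usepackage[hscale=0.8,vscale=0.8,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\lV}{\underline{V}}
\newcommand{\uV}{\overline{V}}
\newcommand{\AH}{\mathrm{AH}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Capacity with Coded Intrinsic State Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
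\maketitle

\begin{abstract}
The intrinsic state of a channel is the random map that turns its input into its output. The capacity has a simple formula when the decoder knows this state and when it knows nothing about it. We study the case in between, where the decoder receives a rate-limited description of the state. Ahlswede and Han conjectured a single-letter formula for this problem in 1983. We prove that no algorithm approximates the capacity within any fixed additive error, although the channel is classical, finite and memoryless. The same holds when the encoder also receives the description. Hence the conjectured formula is incorrect, and so is every computable replacement for it. The proof is a reduction from $\mathrm{MIP}^*=\mathrm{RE}$. Its main ingredient is a converse for vector Gaussian channels, based on the Blaschke--Santal\'o inequality, which applies to arbitrary nonlinear codes.
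\end{abstract}

\section{Introduction}

Any discrete channel can be realized by drawing a map from inputs to outputs at random and applying it to the input. Yang, Xu, Chen and Zhang \cite{YXCZ} call this map the intrinsic state. They measure the ultimate benefit of probing a channel by the capacity obtained when the intrinsic state is revealed. An actual probe reports a limited number of bits, and one would like to know what those bits are worth.

This question has a long history. Suppose that a helper observes the i.i.d.\ states of a channel $W(y\mid x,s)$ and describes them to the decoder at rate $R$. Ahlswede and Han \cite[Section~V]{AH} showed that the rate
\begin{equation}\label{eq:AH}
\max\{I(X;Y\mid U)\colon I(S;U\mid Y)\le R\}
\end{equation}
is achievable, where the maximum is over $p(x)p(u\mid s)$ with $|\mathcal U|\le|\mathcal S|+1$. They conjectured that it is the capacity. The same rate follows from \cite{HE} and from compress-and-forward relaying \cite{CE}. The conjecture has been confirmed when $S$ is a function of $(X,Y)$ \cite{CK}, for modulo-sum channels \cite{ARY}, and for a class of erasure channels \cite{TU}. Upper bounds for general channels are given in \cite{TU,EGN}. If the helper also knows the message and its description reaches both terminals, the capacity is known \cite{LWY}.

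We show that the problem of Ahlswede and Han has no computable answer. A small example indicates the reason. Take two uses of the channel $Y_i=X_i+S_i+N_i$, with Gaussian state $S_i$, Gaussian noise $N_i$, and a weak signal. If $X_1$ and $X_2$ are independent, the helper has to describe both states in order to remove their effect. If $X_1=X_2$, the signal carries nearly the same information, and a description of $S_1+S_2$ is enough. So the helper pays for the dimension of the subspace that contains the codewords, and this subspace need not be aligned with the time axis. On a channel with inputs in $\R^d$, a code of length $n$ chooses a subspace of $\R^d\otimes\R^n$. We tune the channel so that the good subspaces correspond to the perfect entangled strategies of a given two-player game. The block length then plays the part of the dimension of the entangled state.

The paper makes three contributions.

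1) We prove that the capacity with a coded state at the decoder, or at both terminals, cannot be approximated by any algorithm (Theorems~\ref{thm:gap} and \ref{thm:main}). This remains true when the state is intrinsic.

2) We deduce that no $k$-letter version of \eqref{eq:AH}, with $k$ a computable function of the channel, stays within a constant of the capacity (Corollary~\ref{cor:AH}).

3) We prove a converse that charges the helper for every direction in which an arbitrary codebook varies (Theorem~\ref{thm:converse}). It avoids the need to prove that Gaussian codes are exactly optimal.

Earlier impossibility results concern other models. Capacity is uncomputable for channels with memory \cite{EP}, and exact solvability is undecidable for network coding \cite{Li}. Nonlocal games were embedded in multiple-access channels in \cite{LALS}, where the undecidability comes from entanglement shared by the senders. No terminal in our model has a quantum resource.

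Several tools are borrowed. Undecidability comes from the theorem of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}. The passage from games to packings of projections on a graph follows \cite{MRV}, and robust reductions of this kind appear in \cite{MSS}. Our converse combines Fathi's transport form of the Santal\'o inequality \cite{Fathi} with the logarithmic Laplace method of convex geometry \cite{KM} and with an auxiliary receiver in the spirit of \cite{GN}. Convex geometry was applied to relay converses by Liu \cite{Liu}.

Section~\ref{sec:notations} fixes the notation and Section~\ref{sec:results} states the results. They are proved in Section~\ref{sec:proofs}, with two reductions deferred to the appendices.

\section{Notations}\label{sec:notations}

\begin{description}
\item[$\log$] The natural logarithm. Information is measured in nats.
\item[$h$, $h_b$] Differential entropy and the binary entropy function.
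\item[$|x|$] The Euclidean norm of a column vector, or the size of a set.
\item[$\|Z\|_{L^p}$] $(\E|Z|^p)^{1/p}$, for a random vector $Z$.
\item[$\|A\|$, $\|A\|_2$] The operator norm and the Frobenius norm.
\item[$\Id$, $\preceq$] The identity matrix and the positive semidefinite order.
\item[$\R^d\otimes\R^n$] The space of $n$-tuples of vectors in $\R^d$. A $d\times d$ matrix $A$ acts on it as $A\otimes\Id$, which is again written $A$. The $t$-th \emph{block} of a vector is its component in $e_t\otimes\R^n$, where $e_1,\dots,e_d$ is the standard basis.
\end{description}

\section{Definitions and Main Results}\label{sec:results}

\begin{definition}
A \emph{channel with state} $\W$ consists of finite alphabets $\mathcal X,\mathcal S,\Y$, a state distribution $p_S$, and a transition law $W(y\mid x,s)$. It is used memorylessly, with i.i.d.\ states independent of the message. A helper maps $S^n$ to a description $J$ with at most $e^{nR}$ values, and the decoder observes $(Y^n,J)$. For $f=01$ the codeword is a function of the message. For $f=11$ it is a function of the message and $J$. We write $C_f(\W,R)$ for the supremum of the rates achievable with vanishing average error probability.
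\end{definition}

A distribution $\lambda$ on the maps $\mathcal X\to\Y$ defines a channel with state by $S\sim\lambda$ and $Y=S(X)$. We denote this channel by $\lambda$ as well. At $R=0$, $C_f(\lambda,R)$ is the capacity of the averaged channel. For $R>H(\lambda)$ it is the quantity $C_f(\lambda)$ of \cite{YXCZ}. Both values are computable.

\begin{theorem}\label{thm:gap}
There is an algorithm that, given a Turing machine $\M$ and an integer $c\ge1$, outputs finite alphabets $\mathcal X,\Y$, a rational distribution $\lambda$ on the maps $\mathcal X\to\Y$, and rational numbers $a$ and $\theta\in(0,1/2]$ with the following properties.

(a) If $\M$ halts, then $C_{01}(\lambda,R)\ge a+\theta R+c$ for some $R\ge0$.

(b) If $\M$ does not halt, then $C_{11}(\lambda,R)\le a+\theta R$ for all $R\ge0$.
\end{theorem}

\begin{theorem}\label{thm:main}
Fix $f\in\{01,11\}$ and $c>0$. No algorithm, given rational $\lambda$ and $R$, approximates $C_f(\lambda,R)$ within $c$. More generally, no algorithm lists valid rational upper bounds on $C_f(\lambda,R)$ whose infimum is always at most $C_f(\lambda,R)+c$.
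\end{theorem}

Theorem~\ref{thm:main} excludes every capacity formula that can be evaluated numerically. In particular, it excludes all max--min expressions in mutual informations with computable cardinality bounds. Its second part shows that no effectively generated hierarchy of converse bounds converges to the capacity for all channels.

Let $\AH_k(\W,R)$ be $1/k$ times the value of \eqref{eq:AH} for $k$ uses of $\W$ at description rate $kR$, improved by time sharing.

\begin{corollary}\label{cor:AH}
For every computable function $\lambda\mapsto k(\lambda)\ge1$ and every $c>0$, there are a rational $\lambda$ and a rate $R$ such that
\[
C_{01}(\lambda,R)>\AH_{k(\lambda)}(\lambda,R)+c.
\]
\end{corollary}

Part (b) of Theorem~\ref{thm:gap} rests on the following inequality.

\begin{theorem}\label{thm:converse}
Let $0<\theta\le1/2$, and let $S$ and $N$ be standard normal vectors in $\R^m$. Let $J$ take finitely many values, with $N$ independent of $(S,J)$. Let $X\in\R^m$ take finitely many values and be conditionally independent of $(S,N)$ given $J$. Then there is a random variable $\Omega$, of which $J$ is a function, such that
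\begin{multline}\label{eq:converse}
I(X;X+S+N\mid J)+I(X;\Omega\mid J)
+\frac\theta2\,\E\log\det\Big(\Id+\frac{\Cov(X\mid\Omega)}{9\theta}\Big)\\
\le\frac12\,\E\tr\Cov(X\mid J)+\theta H(J)+\frac{\theta m}2.
\end{multline}
\end{theorem}

The first term on the right is the low-power rate with full state information. If the helper's rate has price $\theta$, then \eqref{eq:converse} says that a direction of variance $v\gg\theta$ costs about $\frac\theta2\log(v/\theta)$. Gaussian quantization of the state has the same cost. A codebook can escape the charge only by giving information to $\Omega$, and it then pays through the second term on the left.

\begin{remark}
The alphabets in Theorem~\ref{thm:gap} grow with $\M$. We make no claim about alphabets of a fixed size, or about the case in which only the encoder receives the description.
\end{remark}

\section{Proofs of Main Results}\label{sec:proofs}

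For a price $\theta>0$, define
\begin{align*}
\lV(\W)&=\sup\tfrac1n\big[I(X^n;Y^n\mid U)-\theta I(S^n;U)\big],\\
\uV(\W)&=\sup\tfrac1n\big[I(X^n;Y^n\mid J)-\theta H(J)\big].
\end{align*}
The first supremum is over $n$ and all $X^n$ independent of $(S^n,U)$. The second is over $n$, all finite-valued $J$ jointly distributed with $S^n$, and all $X^n$ conditionally independent of $S^n$ given $J$. In both, $Y^n$ is generated from $(X^n,S^n)$ by the channel. It makes no difference whether $U$ is finite-valued, because $I(X^n;Y^n\mid U)=I(X^n;Y^n,U)$ is approached by quantizing $U$. We have
\begin{equation}\label{eq:sandwich}
\lV(\W)\le\sup_R\,[C_{01}(\W,R)-\theta R]\le\sup_R\,[C_{11}(\W,R)-\theta R]\le\uV(\W).
\end{equation}
The first inequality is the achievability of \eqref{eq:AH} for $n$ uses of the channel, together with $I(S^n;U\mid Y^n)\le I(S^n;U)$. The last follows from Fano's inequality. It therefore suffices to build a channel with $\lV$ large if $\M$ halts and $\uV$ small otherwise.

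\subsection{The Converse Inequality}

Fathi \cite{Fathi} proved that
\[
W_2(\mu_0,\mu_1)^2\le2D(\mu_0\|\mu_G)+2D(\mu_1\|\mu_G)
\]
whenever $\mu_0$ is centered. Here $\mu_G$ is the standard normal law on $\R^m$ and $W_2$ is the quadratic Wasserstein distance. A coupling given by the gradient of a convex function is optimal for $W_2$. Expanding both sides gives the following form. If $\chi$ is such a gradient, and $T$ and $\chi(T)$ have finite second moments and finite entropies, then
\begin{equation}\label{eq:santalo}
h(T)+h(\chi(T))\le\E\langle T-\E T,\chi(T)\rangle+m\log2\pi.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Subtracting $\E[X\mid J]$ from $X$ changes no term of \eqref{eq:converse}, so assume $\E[X\mid J]=0$. Put $Y_0=S+N$. Given $(J,Y_0)=(j,y)$, let $\bar s$ be the mean of $S$, let $\nu$ be the density of $S-\bar s$, and let
\[
\psi(x)=\log\int e^{\langle x,t\rangle}\nu(t)\,dt.
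\]
These objects depend on $(j,y)$. Given $Y_0=y$ alone, $S$ is normal with mean $y/2$ and covariance $\Id/2$. Bayes' rule therefore gives
\begin{equation}\label{eq:density}
\nu(t)\le\frac{\pi^{-m/2}e^{-|t+\bar s-y/2|^2}}{P(j\mid y)}.
\end{equation}
Thus $\psi$ is finite, smooth and convex, and $\psi\ge0$ by Jensen's inequality. Let $\Delta=\E\psi(X)$, with the expectation taken over $(J,Y_0,X)$.

\emph{Step 1: the loss of rate.} Let $p_j$ be the density of $Y_0$ given $J=j$. It is a mixture of shifted standard normal densities, and so
\[
\log\frac{p_j(y)}{p_j(y+x)}=\frac{|x|^2}2+\langle x,y-\bar s\rangle-\psi(x).
\]
The mean of the left side over $y\sim p_j$ is the divergence of the law of $x+Y_0$ from that of $Y_0$, given $J=j$. The middle term on the right has mean $\langle x,\E[N\mid J=j]\rangle=0$. Mutual information is at most the average divergence from any fixed law. Hence
\begin{equation}\label{eq:step1}
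I(X;X+Y_0\mid J)\le\tfrac12\E|X|^2-\Delta.
\end{equation}
In particular, $\Delta$ is finite.

\emph{Step 2: the auxiliary receiver.} Given $(J,Y_0,X)=(j,y,x)$, draw $T$ from the density
\[
\nu_x(t)=\nu(t)\,e^{\langle x,t\rangle/3-\psi(x/3)},
\]
and put $\Omega=(J,Y_0,T)$. The mean of $\nu_x$ is $\nabla\psi(x/3)$. By convexity,
\[
\psi(x)\ge\psi(x/3)+\tfrac23\langle x,\nabla\psi(x/3)\rangle.
\]
Since $\psi\ge0$, it follows that
\begin{equation}\label{eq:tilt}
D(\nu_x\|\nu)\le\tfrac13\langle x,\nabla\psi(x/3)\rangle\le\tfrac12\psi(x).
\end{equation}
As $X$ is independent of $Y_0$ given $J$, we obtain
\begin{equation}\label{eq:step2}
I(X;\Omega\mid J)=I(X;T\mid J,Y_0)\le\Delta/2.
\end{equation}

\emph{Step 3: the cost of the description.} In this step we condition on $(J,Y_0)=(j,y)$, and write $\Delta'$ for the conditional mean of $\psi(X)$. The density of $T$ is $\nu e^{\phi}$, where
\[
\phi(t)=\log\sum_xP(x\mid j)\,e^{\langle x,t\rangle/3-\psi(x/3)}.
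\]
By \eqref{eq:tilt} and convexity of divergence, $D(\nu e^\phi\|\nu)\le\Delta'/2$. Using \eqref{eq:density},
\begin{equation}\label{eq:hT}
\begin{split}
h(T)&=-\E\log\nu(T)-D(\nu e^\phi\|\nu)\\
&\ge\tfrac m2\log\pi+\tr\Cov(T)+\log P(j\mid y)-\Delta'/2.
\end{split}
\end{equation}
Differentiating $\phi$ gives
\[
\nabla\phi(T)=\tfrac13\E[X\mid\Omega],\qquad
\nabla^2\phi(T)=\tfrac19\Cov(X\mid\Omega).
\]
The map $\chi(t)=t+\nabla\phi(t)/\theta$ is the gradient of a smooth strongly convex function, and hence a diffeomorphism. Therefore
\[
h(\chi(T))=h(T)+\E\log\det\big(\Id+\Cov(X\mid\Omega)/(9\theta)\big).
\]
Since $X$ is centered, \eqref{eq:tilt} also gives
\[
\E\langle T-\E T,\chi(T)\rangle
=\tr\Cov(T)+\frac{\E\langle T,X\rangle}{3\theta}
\le\tr\Cov(T)+\frac{\Delta'}{2\theta}.
\]
Insert the last two displays and \eqref{eq:hT} into \eqref{eq:santalo}. The result is
\[
\E\log\det\big(\Id+\Cov(X\mid\Omega)/(9\theta)\big)
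\le\frac{\Delta'}{2\theta}+\Delta'+m\log2-2\log P(j\mid y).
\]
Now average over $(j,y)$ and multiply by $\theta/2$. Because $\theta\le1/2$ and $H(J\mid Y_0)\le H(J)$,
\[
\frac\theta2\,\E\log\det\big(\Id+\Cov(X\mid\Omega)/(9\theta)\big)
\le\frac\Delta2+\frac{\theta m}2+\theta H(J).
\]
Adding \eqref{eq:step1} and \eqref{eq:step2} proves the theorem.
\end{proof}

\subsection{A Matrix Problem}

We start from a consequence of $\mathrm{MIP}^*=\mathrm{RE}$, which is derived in Appendix~\ref{app:games}.

\begin{proposition}\label{prop:graph}
From $\M$ one can compute a simple graph on $\{1,\dots,d\}$, $d\ge2$, and an integer $\kappa\le d$ with the following properties. Write $s\sim t$ for adjacency and put $\delta=1/(100d^4)$.

(a) If $\M$ halts, then for some $n$ there are real $n\times n$ orthogonal projections $P_1,\dots,P_d$ with $P_sP_t=0$ for $s\sim t$ and $\sum_t\tr P_t=\kappa n$.

(b) Otherwise, for every $n$ and all real symmetric $n\times n$ matrices $0\preceq P_t\preceq\Id$,
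\[
\sum_t\tr P_t-\sum_{(s,t)\colon s\sim t}\tr(P_sP_t)\le(\kappa-\delta)n,
\]
where the second sum is over ordered pairs.
\end{proposition}

We represent the graph by vectors. Let $\Gamma$ be the identity plus $1/(2d)$ times the adjacency matrix. Its eigenvalues lie in $[1/2,3/2]$. By Cholesky factorization there are unit vectors $v_1,\dots,v_d\in\R^d$ with Gram matrix $\Gamma$ such that
\[
\spn(v_t,\dots,v_d)=\spn(e_t,\dots,e_d)=:F_t\qquad(1\le t\le d).
\]
Put $\sigma=1/(16d^3)$.

\begin{proposition}\label{prop:packing}
Suppose that $\M$ does not halt. Let $u_1,\dots,u_r$ be orthonormal in $\R^d\otimes\R^n$, and let $t_1,\dots,t_r$ be vertices. Let $\rho_j$ be the squared distance from $u_j$ to $v_{t_j}\otimes\R^n$. Then
\[
\sigma r-\sum_j\rho_j\le\sigma(\kappa-\delta)n.
\]
\end{proposition}

\begin{proof}
Let $Q_t$ be the matrix whose columns are the $u_j$ with $t_j=t$. Write $Q_t=v_t\otimes Z_t+E_t$, where $Z_t=(v_t^\T\otimes\Id)Q_t$. Then $\|Z_t\|\le1$ and
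\[
\rho:=\sum_j\rho_j=\sum_t\|E_t\|_2^2.
\]
The matrices $P_t=Z_tZ_t^\T$ satisfy $0\preceq P_t\preceq\Id$ and $\sum_t\tr P_t=r-\rho$. For $s\sim t$,
\[
0=Q_s^\T Q_t=\tfrac1{2d}Z_s^\T Z_t+(v_s\otimes Z_s)^\T E_t+E_s^\T Q_t.
\]
Hence
\[
\tr(P_sP_t)=\|Z_s^\T Z_t\|_2^2\le8d^2\big(\|E_s\|_2^2+\|E_t\|_2^2\big).
\]
The sum over ordered adjacent pairs is at most $16d^2(d-1)\rho$. Proposition~\ref{prop:graph}(b) now gives $r-16d^3\rho\le(\kappa-\delta)n$.
\end{proof}

Next we construct a quadratic form that singles out $v_t$ within $F_t$. Let $\pi_s$ be the linear map with $\pi_sv_t=v_t$ for $t\ge s$ and $\pi_sv_t=0$ for $t<s$. Define
\[
B=\sum_{s=1}^d\pi_s^\T\pi_s.
\]
The eigenvalue bounds on $\Gamma$ give $\|\pi_s\|^2\le3$, so $0\preceq B\preceq3d\,\Id$. If $u\in F_t\otimes\R^n$, then $\pi_su=u$ for $s\le t$, and $u-\pi_{t+1}u\in v_t\otimes\R^n$, where $\pi_{d+1}=0$. Consequently
\begin{equation}\label{eq:B}
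u^\T Bu\ge t|u|^2+\operatorname{dist}(u,v_t\otimes\R^n)^2
\qquad(u\in F_t\otimes\R^n).
\end{equation}
For $u\in v_t\otimes\R^n$ we have $u^\T Bu=t|u|^2$.

We now fix the parameters. Put
\[
\epsilon=\frac{\sigma\delta}{60d^3},\qquad
\gamma=\frac{\epsilon\sigma\delta}{20}=3d^3\epsilon^2.
\]
Choose, in this order, a rational $\tau>0$, an integer $L\ge1$ and a rational $\eta>0$ such that
\begin{equation}\label{eq:params}
6d\sqrt{d\tau}\le\gamma,\qquad
d\Big(\log\frac9{\tau^2}+3\Big)\le\gamma L,\qquad
2d\eta\le\gamma,\qquad 2\eta e^L\le1.
\end{equation}
Finally, put
\[
\theta=\frac{\eta^2}{2L},\qquad
c_t=1-\epsilon(t+\sigma),\qquad
\Lambda=\diag\big(e^{Lc_1/2},\dots,e^{Lc_d/2}\big).
\]
Note that $1>c_1>\dots>c_d>0$ and $\theta e^L\le\eta$.

For $x\ge0$ define $g(x)$ by
\begin{equation}\label{eq:g}
\tfrac12\log(1+\eta x)-\tfrac12(\eta-\eta^2)x=\tfrac{\eta^2}4\,g(x).
\end{equation}
Then $g(0)=0$ and $g'(x)=2-2x/(1+\eta x)$. In particular, $g(1)\ge1$ and $g(x)\le2x-x^2/(1+\eta x)$. The maximum of $g$ is attained at $x=1/(1-\eta)$, and is therefore at most $1+2\eta$. For $x\le1$ we have $g(x)\le1-(1-x)^2+\eta$. Together these bounds give
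\begin{equation}\label{eq:gbound}
g(x)+3d\epsilon(1-x)_+\le1+2\eta+3d^2\epsilon^2\qquad(x\ge0).
\end{equation}

For a positive semidefinite matrix $K$ on $\R^d\otimes\R^n$, let
\[
\Phi(K)=\tr g(K)-\epsilon\tr(BK)-\frac1L\log\det\Big(\Id+\frac{\Lambda K\Lambda}9\Big).
\]
The first term rewards eigenvalues near $1$. The last term charges about $c_t$ for a direction whose first significant block is the $t$-th. By \eqref{eq:B}, such a direction is profitable only if it is close to $v_t\otimes\R^n$.

\begin{proposition}\label{prop:matrix}
If $\M$ does not halt, then for all $n$ and all $K\succeq0$,
\[
\Phi(K)+\frac{dn}L\le n(\epsilon\sigma\kappa-16\gamma).
\]
\end{proposition}

\begin{proof}
Let $\Pi$ be the spectral projection of $K$ for the eigenvalues larger than $\tau$, and let $r$ be its rank. Denote these eigenvalues by $\mu_1,\dots,\mu_r$. Since $0\preceq B\preceq3d\,\Id$,
\[
\tr(BK)\ge\tr(B\Pi)-3d\sum_i(1-\mu_i)_+.
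\]
Each remaining eigenvalue contributes at most $2\tau$ to $\tr g(K)$. By \eqref{eq:gbound},
\begin{equation}\label{eq:m1}
\tr g(K)-\epsilon\tr(BK)\le r-\epsilon\tr(B\Pi)+dn(2\eta+3d^2\epsilon^2+2\tau).
\end{equation}

Choose an orthonormal basis $u_1,\dots,u_r$ of the range of $\Pi$ that diagonalizes the form $|\Lambda u|^2$ on that range. Let $t_j$ be the first block of $u_j$ whose squared norm is at least $\tau$. It exists because $\tau\le1/d$. Then $|\Lambda u_j|^2\ge\tau e^{Lc_{t_j}}$. As $K\succeq\tau\Pi$,
\begin{equation}\label{eq:m2}
\log\det\Big(\Id+\frac{\Lambda K\Lambda}9\Big)
\ge\sum_j\log\Big(1+\frac\tau9|\Lambda u_j|^2\Big)
\ge\sum_j\Big(Lc_{t_j}-\log\frac9{\tau^2}\Big).
\end{equation}

Write $u_j=u'+u''$, where $u''$ is the orthogonal projection of $u_j$ on $F_{t_j}\otimes\R^n$. Then $|u'|^2\le d\tau\le1$. With $\rho_j$ as in Proposition~\ref{prop:packing}, the squared distance from $u''$ to $v_{t_j}\otimes\R^n$ is $\rho_j-|u'|^2$. So \eqref{eq:B} gives
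\begin{equation}\label{eq:m3}
u_j^\T Bu_j\ge t_j+\rho_j-(t_j+1)|u'|^2-6d|u'|
\ge t_j+\rho_j-8d\sqrt{d\tau}.
\end{equation}

We combine \eqref{eq:m1}--\eqref{eq:m3}, using $1-\epsilon t-c_t=\epsilon\sigma$ and $2\tau+8\epsilon d\sqrt{d\tau}\le6\sqrt{d\tau}$. This yields
\[
\Phi(K)+\frac{dn}L\le\epsilon\Big(\sigma r-\sum_j\rho_j\Big)
+dn\Big(2\eta+3d^2\epsilon^2+6\sqrt{d\tau}+\frac{\log(9/\tau^2)+1}L\Big).
\]
The first term is at most $n(\epsilon\sigma\kappa-20\gamma)$ by Proposition~\ref{prop:packing}. The second is at most $4\gamma n$ by \eqref{eq:params}.
\end{proof}

\subsection{The Channel}

Put $\gamma_0=\eta^2\gamma/4$ and
\[
A_0=\tfrac12(\eta-\eta^2)\Id+\tfrac14\eta^2\epsilon B,\qquad
A=A_0+\tfrac\theta2\Lambda^2.
\]
Then $0\preceq A_0\preceq A\preceq\Id$, and \eqref{eq:g} shows that
\begin{equation}\label{eq:identity}
\tfrac12\log\det(\Id+\eta K)-\tr(A_0K)=\tfrac{\eta^2}4\big(\tr g(K)-\epsilon\tr(BK)\big).
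\end{equation}

Choose $\xi>0$ such that $1/\xi$ is an integer and $140\,d\,e^{L/2}\xi\le\gamma_0$. We use two scalar quantizers, applied to vectors coordinatewise.

The first, $x\mapsto[x]$, rounds toward zero to a multiple of $\xi$ and clips at $\pm1/\xi$. It satisfies $|[x]|\le|x|$ and $|[x]-x|\le\xi(1+x^2)$.

The second, $s\mapsto\hat s$, divides $\R$ into finitely many intervals of equal standard normal probability and returns the centroid of the interval containing $s$. We take enough intervals to make the mean squared error for a standard normal variable less than $\xi^2$. The quantized variable is centered and has variance at most one.

Let $b=d/\xi^2$. Choose an integer $\ell$ such that $p_0=b/(\ell\log2)$ satisfies $p_0\le1/2$ and $h_b(p_0)\le\gamma_0$.

\begin{definition}
The channel $\W_0$ is defined as follows. Let $S,N,N'$ be independent standard normal vectors in $\R^d$. The state is $\hat S$. The input is a pair $(x,z)$, where $x\in\R^d$ satisfies $[x]=x$ and $z\in\{0,1\}^\ell$. The output is $([Y'],[Y''],Y''')$, where
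\[
Y'=\sqrt\eta\,x+N',\qquad Y''=\sqrt\theta\,\Lambda x+S+N.
\]
Independently of $(S,N,N')$, the component $Y'''$ equals $z$ with probability $(b-x^\T Ax)/(\ell\log2)$, and is an erasure otherwise.
\end{definition}

All alphabets of $\W_0$ are finite, its state is uniform, and its transition probabilities are computable reals. Only $Y''$ is affected by the state. The role of $Y'''$ is to impose the input cost $x^\T Ax$ without a cost constraint.

\begin{proposition}\label{prop:channel}
Let $a_0=b+\eta^2\epsilon\sigma\kappa/4$. If $\M$ halts, then $\lV(\W_0)\ge a_0-2\gamma_0$. Otherwise $\uV(\W_0)\le a_0-15\gamma_0$.
\end{proposition}

\begin{proof}
We consider $n$ uses, put $m=dn$, and regard $X,S,N,N',Y',Y''$ as vectors in $\R^d\otimes\R^n$. The second input sequence is $Z$, and the whole output is $Y$.

(Non-halting case) Let $(X,Z)$ and $J$ be admissible in the definition of $\uV$. Bounding the entropy of $Y'''$ letter by letter gives
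\[
H(Y''')\le n\gamma_0+nb-\E X^\T AX.
\]
The vectors $Y'$ and $Y''$ are conditionally independent given $(X,J)$. Removing the output quantizers, we get
\begin{equation}\label{eq:c1}
I(X,Z;Y\mid J)\le I(X;Y'\mid J)+I(X;Y''\mid J)+n(b+\gamma_0)-\E X^\T AX.
\end{equation}

Apply Theorem~\ref{thm:converse} to $\sqrt\theta\,\Lambda X$, which is an invertible function of $X$, and generate $\Omega$ independently of $N'$. With $K_\Omega=\Cov(X\mid\Omega)$, this gives
\begin{multline}\label{eq:c2}
I(X;Y''\mid J)+I(X;\Omega\mid J)-\theta H(J)\\
\le\frac\theta2\,\E|\Lambda X|^2
-\frac\theta2\,\E\log\det\Big(\Id+\frac{\Lambda K_\Omega\Lambda}9\Big)+\frac{\theta m}2.
\end{multline}
The normal law maximizes entropy for a given covariance, so
\begin{equation}\label{eq:c3}
\begin{split}
I(X;Y'\mid J)&\le I(X;\Omega\mid J)+I(X;Y'\mid\Omega)\\
&\le I(X;\Omega\mid J)+\tfrac12\E\log\det(\Id+\eta K_\Omega).
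\end{split}
\end{equation}
Also, $\E X^\T AX\ge\frac\theta2\E|\Lambda X|^2+\E\tr(A_0K_\Omega)$, because $A_0\succeq0$. Combining this with \eqref{eq:identity}--\eqref{eq:c3} and $\theta/2=\eta^2/(4L)$, we find
\[
I(X,Z;Y\mid J)-\theta H(J)\le n(b+\gamma_0)+\frac{\eta^2}4\Big(\E\Phi(K_\Omega)+\frac mL\Big).
\]
By Proposition~\ref{prop:matrix}, the right side is at most $n(a_0-15\gamma_0)$.

(Halting case) Take $n$ and $P_1,\dots,P_d$ from Proposition~\ref{prop:graph}(a). For each $t$, form the vectors $v_t\otimes w$, with $w$ running through an orthonormal basis of the range of $P_t$. This gives $r=\kappa n\le m$ vectors $u_j$, with labels $t_j$. They are orthonormal, since for $s\ne t$ either $v_s\perp v_t$ or $P_sP_t=0$. Let $Q$ be the matrix with these columns, and put
\[
\Pi=QQ^\T,\qquad M=Q^\T\Lambda^2Q.
\]

We first ignore quantization. Let $G$ and $N''$ be standard normal in $\R^r$, independent of each other and of $(S,N,N')$. Use the input $QG$ and the description $U_0=Q^\T\Lambda S+N''$. From the outputs and $U_0$ one can form $O=(O_1,O_2)$, where
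\begin{align*}
O_1&=Q^\T Y'=\sqrt\eta\,G+Q^\T N',\\
O_2&=Q^\T\Lambda Y''-U_0=\sqrt\theta\,MG+Q^\T\Lambda N-N''.
\end{align*}
The two noise terms are independent, with covariances $\Id$ and $M+\Id$. Let $\mu_1,\dots,\mu_r\le e^L$ be the eigenvalues of $M$, and put $y_i=\theta\mu_i^2/(\mu_i+1)$. Then
\[
I(G;O)=\tfrac12\sum_i\log(1+\eta+y_i).
\]
Since $\theta(\mu_i-1)\le y_i\le\theta e^L\le\eta$ and $2\eta e^L\le1$,
\[
\log(1+\eta+y_i)-\log(1+\eta)\ge y_i(1-2\eta)\ge\theta\mu_i-2\theta.
\]
Hence $I(G;O)\ge\frac r2\log(1+\eta)+\frac\theta2\tr M-\theta r$. Moreover, $u_j\in F_{t_j}\otimes\R^n$, so Hadamard's inequality gives
\[
\log\det(\Id+M)\le\sum_j\log(1+|\Lambda u_j|^2)\le\sum_j(Lc_{t_j}+1).
\]
Now use \eqref{eq:identity}, $\tr(A\Pi)=\tr(A_0\Pi)+\frac\theta2\tr M$, $g(1)\ge1$ and $u_j^\T Bu_j=t_j$. We obtain
\begin{equation}\label{eq:ideal}
\begin{split}
I(G;O)-\tr(A\Pi)-\frac\theta2\log\det(\Id+M)
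&\ge\frac{\eta^2}4\Big(\sum_j(1-\epsilon t_j-c_{t_j})-\frac{3r}L\Big)\\
&\ge n(a_0-b-\gamma_0).
\end{split}
\end{equation}

On the channel $\W_0$ itself, we use $X=[QG]$, an independent uniform $Z$, and $U=Q^\T\Lambda\hat S+N''$. Since $\Cov(\hat S)\preceq\Id$,
\[
I(\hat S;U)\le\tfrac12\log\det(\Id+M).
\]
Let $\hat O=(Q^\T[Y'],\,Q^\T\Lambda[Y'']-U)$, built from the same Gaussian vectors as $O$. Every scalar passed to $[\,\cdot\,]$ has $L^4$ norm at most $3\cdot3^{1/4}$, so its rounding error has $L^2$ norm at most $17\xi$. It follows that
\[
\E X^\T AX\le\tr(A\Pi)+34\xi m,\qquad
\|\hat O-O\|_{L^2}\le70e^{L/2}\xi\sqrt m\le\sqrt m.
\]

Write $O=\Xi G+\text{noise}$, with noise covariance $\Sigma_0\succeq\Id$. Given $O$, the vector $G$ is normal with covariance $\Sigma=(\Id+\Xi^\T\Sigma_0^{-1}\Xi)^{-1}$ and mean $\Theta O$, where $\Theta=\Sigma\,\Xi^\T\Sigma_0^{-1}$. Note that $\|\Sigma^{-1/2}\Theta\|\le1$. We bound $h(G\mid\hat O)$ by the cross-entropy with the normal law of mean $\Theta\hat O$ and covariance $\Sigma$. This gives
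\begin{align*}
I(G;O)-I(G;\hat O)&\le\tfrac12\big(\E|\Sigma^{-1/2}(G-\Theta\hat O)|^2-r\big)\\
&\le\tfrac12\big((\sqrt r+\|\hat O-O\|_{L^2})^2-r\big)\le105e^{L/2}\xi m.
\end{align*}
Finally, by the chain rule and data processing,
\begin{align*}
I(X,Z;Y\mid U)&\ge I(X;[Y'],[Y''],U)+I(Z;Y'''\mid X)\\
&\ge I(G;\hat O)+nb-\E X^\T AX.
\end{align*}
The total loss relative to \eqref{eq:ideal} is at most $140e^{L/2}\xi m\le n\gamma_0$. Thus $\lV(\W_0)\ge a_0-2\gamma_0$.
\end{proof}

All the parameters of $\W_0$ were chosen from the graph alone. In particular, they do not depend on the dimension $n$ in Proposition~\ref{prop:graph}(a), which is unknown.

\subsection{Completion of the Proofs}

The state of $\W_0$ is not intrinsic, because the helper does not see the noise. The next proposition, proved in Appendix~\ref{app:intrinsic}, removes this difference.

\begin{proposition}\label{prop:intrinsic}
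Let $\W$ have a rational state distribution and computable transition probabilities, and let $\theta,\zeta>0$ be rational. One can compute an integer $k$ and a rational distribution $\lambda$ on the maps between two finite alphabets such that
\[
\lV(\lambda)\ge\lV(\W)+\log k-\zeta,\qquad
\uV(\lambda)\le\uV(\W)+\log k+\zeta.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Apply Proposition~\ref{prop:intrinsic} to $\W_0$ with $\zeta=\gamma_0$, obtaining $k$ and $\lambda_1$. Put $a_1=a_0+\log k-14\gamma_0$. If $\M$ halts, then $\lV(\lambda_1)\ge a_1+11\gamma_0$. Otherwise $\uV(\lambda_1)\le a_1$.

Let $\lambda$ consist of $q$ independent parallel copies of $\lambda_1$, where $11q\gamma_0\ge c+2$. Directly from the definitions, $\lV(\lambda)\ge q\lV(\lambda_1)$ and $\uV(\lambda)\le q\uV(\lambda_1)$. Compute a rational $a\in[qa_1,qa_1+1]$ and apply \eqref{eq:sandwich}.
\end{proof}

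\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $c$ is an integer. An approximation within $c$ yields an upper bound within $2c$, so it suffices to prove the second assertion.

Suppose that the listing algorithm exists. Given $\M$, apply Theorem~\ref{thm:gap} with $c+2$ in place of $c$. Compute a nonnegative integer $R_0\ge(\log|\Y|-a)/\theta$. Run the listing algorithm in parallel for $R=0,1,\dots,R_0$, and stop once each run has produced a bound below $a+\theta R+c+1$.

If $\M$ does not halt, this procedure stops. If $\M$ halts, the rate in Theorem~\ref{thm:gap}(a) is at most $R_0$, because capacity is at most $\log|\Y|$. Rounding that rate up to an integer $R$ gives $C_f(\lambda,R)\ge a+\theta R+c+3/2$, so the procedure never stops. The set of non-halting machines would thus be recursively enumerable, which is false.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AH}]
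We have
\[
\sup_R\,[\AH_k(\lambda,R)-\theta R]
=\tfrac1k\max\big[I(X^k;Y^k\mid U)-\theta I(S^k;U\mid Y^k)\big].
\]
The right side is the maximum of a computable continuous function over a product of simplices, so it is computable from $(\lambda,\theta,k)$. Suppose that the corollary fails for an integer $c$, and apply Theorem~\ref{thm:gap} with $c+1$. For $k=k(\lambda)$, the displayed value is at least $a+1$ if $\M$ halts. It is at most $a$ otherwise, since $\AH_k\le C_{01}$. This would decide the halting problem.
\end{proof}

\section{Conclusion}

The value of the intrinsic state to the decoder is easy to compute when the state is fully revealed. Once the state has to be described at a limited rate, no algorithm can estimate it, even within a fixed number of bits. This gives a negative answer to the problem of Ahlswede and Han. Because the helper is a relay whose observation is independent of the channel input, the obstruction is present in one of the most restricted forms of the relay channel.

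Two questions remain. We do not know whether the capacity is computable for each fixed triple of alphabet sizes. We also do not know whether Theorem~\ref{thm:converse} has an analogue for finite channels that is strong enough to determine new capacities.

\appendix

\section{From Games to Graphs}\label{app:games}

We use $\mathrm{MIP}^*=\mathrm{RE}$ in the following form.

\begin{theorem}[\cite{MIP}]\label{thm:mip}
From a Turing machine $\M$ one can compute a two-player game with a finite question set $\mathcal Q$, a finite answer set $\mathcal A$, and a rational question distribution $\pi$ on $\mathcal Q^2$, with the following properties. If $\M$ halts, the game is won with probability one by projective measurements on a finite-dimensional maximally entangled state. Otherwise every finite-dimensional entangled strategy wins with probability at most $1/2$.
\end{theorem}

The perfect strategy constructed in \cite{MIP} is projective and consistent, that is, synchronous. Its correlations therefore come from a trace on a finite-dimensional $C^*$-algebra \cite{PSSTW}. Restricting to one matrix block gives the maximally entangled form stated above.

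Let $\mathcal L$ be the set of losing tuples $(q,a,q',a')$ with $\pi(q,q')>0$. A measurement on $\mathbb C^n$ is a family of positive semidefinite matrices with sum $\Id$. Suppose that the players share the maximally entangled state, that the first uses measurements $(E_{q,a})_a$, and that the second uses the transposes of $(E'_{q',a'})_{a'}$. They lose with probability
\begin{equation}\label{eq:loss}
\frac1n\sum_{(q,a,q',a')\in\mathcal L}\pi(q,q')\tr(E_{q,a}E'_{q',a'}).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
The vertex set is $\{1,2\}\times\mathcal Q\times\mathcal A$. Make each of the $\kappa=2|\mathcal Q|$ sets $\{i\}\times\{q\}\times\mathcal A$ a clique. Add a \emph{cross edge} between $(1,q,a)$ and $(2,q',a')$ for each tuple in $\mathcal L$.

If $\M$ halts, assign to the vertices the projections of a strategy for which \eqref{eq:loss} vanishes. Adjacent projections have product zero, and the projections of each clique sum to $\Id$. Identifying $\mathbb C^n$ with $\R^{2n}$ proves (a).

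Now suppose that some $P_1,\dots,P_d$ violate the inequality in (b). For each of the $\kappa$ cliques $\mathcal K$, put $T_{\mathcal K}=\sum_{t\in\mathcal K}P_t$. As $P_t^2\preceq P_t$,
\[
\|\Id-T_{\mathcal K}\|_2^2\le n-\tr T_{\mathcal K}
+\sum_{s,t\in\mathcal K,\ s\ne t}\tr(P_sP_t).
\]
Summing over the cliques gives
\[
\sum_{\mathcal K}\|\Id-T_{\mathcal K}\|_2^2
+2\sum_{\text{cross edges }\{s,t\}}\tr(P_sP_t)<\delta n.
\]
Let $R_{\mathcal K}=\max(T_{\mathcal K},1)^{-1/2}$, in the sense of functional calculus. For $t\in\mathcal K$ define
\[
\tilde P_t=R_{\mathcal K}P_tR_{\mathcal K}+|\mathcal A|^{-1}(\Id-T_{\mathcal K})_+.
\]
These matrices form a measurement on each clique. Since $1-x^{-1/2}\le(x-1)/2$ for $x\ge1$,
\[
\|\tilde P_t-P_t\|_2\le2\|\Id-R_{\mathcal K}\|_2+\|\Id-T_{\mathcal K}\|_2\le2\sqrt{\delta n}.
\]
Hence $\tr(\tilde P_s\tilde P_t)\le\tr(P_sP_t)+4n\sqrt\delta$. With these measurements, \eqref{eq:loss} is at most $\delta+4d^2\sqrt\delta=\delta+2/5<1/2$. By Theorem~\ref{thm:mip}, $\M$ halts.
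\end{proof}

\section{Making the State Intrinsic}\label{app:intrinsic}

The idea is to include many independent copies of the noise in the state and to let the encoder select one of them. The helper then does not know which copy to describe.

We use a standard continuity bound. Suppose that $Y^n$ and $\bar Y^n$, with letters in $\Y$, differ in an expected fraction at most $\beta\le1/2$ of the positions. By Fano's inequality, replacing one by the other in a conditional mutual information changes it by at most
\begin{equation}\label{eq:continuity}
n\big(h_b(\beta)+\beta\log|\Y|\big).
\end{equation}
We also use Marton's inequality \cite{Marton}. Any law $P$ on sequences of length $n$ can be coupled with a product law $P'$ so that the expected Hamming distance is at most $\sqrt{nD(P\|P')/2}$.

\begin{proof}[Proof of Proposition~\ref{prop:intrinsic}]
By \eqref{eq:continuity}, we can replace the transition probabilities by rational ones while changing $\lV$ and $\uV$ by at most $\zeta/2$. So assume that $Y=\varphi(X,S,N)$, where $\varphi$ is a function and $N$ is independent noise, uniform on a finite set $\mathcal N$.

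For an integer $k\ge2$, define $\W'$ as follows. Its input is $(x,\omega)$ with $\omega\in\{1,\dots,k\}$. Its state is $(S,\mathbf N)$, where $\mathbf N=(N^{(1)},\dots,N^{(k)})$ consists of independent copies of $N$. Its output is $(\omega,Y)$ with $Y=\varphi(x,S,N^{(\omega)})$. Taking $\omega^n$ uniform and independent of everything else shows that $\lV(\W')\ge\lV(\W)+\log k$.

For the upper bound, let $(X^n,\omega^n)$ and $J$ be admissible for $\uV(\W')$. The quantity to be bounded is
\begin{equation}\label{eq:objective}
H(\omega^n\mid J)+I(X^n;Y^n\mid J,\omega^n)-\theta H(J).
\end{equation}
We may assume that
\begin{equation}\label{eq:wlog}
\theta H(J)+\big(n\log k-H(\omega^n\mid J)\big)\le n\log|\Y|.
\end{equation}
Otherwise \eqref{eq:objective} is at most $n\log k$, which suffices because $\uV(\W)\ge0$.

Let $\tilde N_i=N_i^{(\omega_i)}$ be the selected noise, and put
\begin{align*}
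D_0&=n\log|\mathcal N|-H(\tilde N^n\mid S^n,J,\omega^n),\\
\alpha_{i,w}(j)&=\log|\mathcal N|-H(N_i^{(w)}\mid S^n,\mathbf N^{i-1},J=j).
\end{align*}
Given $J$, the sequence $\omega^n$ is independent of the states. The chain rule therefore gives
\begin{equation}\label{eq:D0}
D_0\le\E\sum_{i,w}P(\omega_i=w\mid J)\,\alpha_{i,w}(J).
\end{equation}
By subadditivity of entropy,
\[
\E\sum_{i,w}\alpha_{i,w}(J)\le I(\mathbf N^n;J\mid S^n)\le H(J).
\]
So the terms of \eqref{eq:D0} with $P(\omega_i=w\mid J)\le k^{-1/2}$ contribute at most $H(J)/\sqrt k$.

For given $i$ and $j$, at most $\sqrt k$ values of $w$ have larger probability. If their total probability is $p_{i,j}$, then
\[
H(\omega_i\mid J=j)\le\log2+\log k-\tfrac12p_{i,j}\log k.
\]
Using $0\le\alpha_{i,w}\le\log|\mathcal N|$ and \eqref{eq:wlog}, we conclude that
\[
\frac{D_0}n\le\frac{\log|\Y|}{\theta\sqrt k}
+\frac{2\log|\mathcal N|\,\log(2|\Y|)}{\log k}=:2\beta_k^2.
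\]

Apply Marton's inequality conditionally on $(S^n,J,\omega^n,X^n)$. The conditional law of $\tilde N^n$ does not depend on $X^n$, so its average divergence from the uniform law is $D_0$. We obtain a uniform $\bar N^n$, independent of $(S^n,J,\omega^n,X^n)$, that differs from $\tilde N^n$ in an expected fraction at most $\beta_k$ of the positions.

Put $\bar Y_i=\varphi(X_i,S_i,\bar N_i)$. Then $(X^n,S^n,J,\bar Y^n)$ is admissible for $\uV(\W)$, and $\bar Y^n$ is independent of $\omega^n$ given $(X^n,J)$. Therefore
\[
I(X^n;\bar Y^n\mid J,\omega^n)\le I(X^n;\bar Y^n\mid J)\le n\uV(\W)+\theta H(J).
\]
Since $\beta_k\to0$, we can compute a $k$ for which $\beta_k\le1/2$ and \eqref{eq:continuity} with $\beta=\beta_k$ is at most $n\zeta/2$. For this $k$, \eqref{eq:objective} is at most $n(\log k+\uV(\W)+\zeta/2)$.

Finally, let $\lambda$ be the law of the input-output map determined by $(S,\mathbf N)$. It is rational. A description of this map is a description of $(S,\mathbf N)$, so $\uV(\lambda)\le\uV(\W')$. Replacing $(S,\mathbf N)$ by the map leaves the output unchanged and does not increase the mutual information between the state and $U$. Hence $\lV(\lambda)\ge\lV(\W')$.
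\end{proof}

\end{document}
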